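\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\RP{\mathbb{R}P}
\newcommand\cN{\mathcal{N}}
\newcommand\cL{\mathcal{L}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\SSi{\operatorname{SS}^{\infty}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Tight contact manifolds with overtwisted connected sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

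\begin{abstract}
In every dimension $2q{+}1\geq 15$ we construct two closed tight contact manifolds whose connected sum is overtwisted. Thus Colin's connected sum theorem fails in high dimensions, and the boundary sum of two tight open books can be overtwisted. The proof uses a tightness criterion for contact surgeries, which is stated in terms of twisted sheaves and works in any characteristic. We also obtain non-loose Legendrian spheres whose connected sum is loose.
\end{abstract}

\maketitle

\section{Introduction}

By work of Giroux and Mohsen \cite{Gi}, every closed contact manifold is carried by an open book with Weinstein pages. Each side of this correspondence has a class governed by an $h$-principle: the flexible Weinstein manifolds of Cieliebak--Eliashberg \cite{CE} and the overtwisted contact structures of Borman--Eliashberg--Murphy \cite{BEM}. Bowden and Crowley \cite{BC} showed that the two classes do not match. In dimension $2q{+}1\geq7$, torsion in $H_q$ rules out flexible pages whenever $c_1$ vanishes on spheres, even for an overtwisted structure.

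This leaves the problem of what does separate the tight open books from the overtwisted ones. The obstruction in \cite{BC} is additive under connected sum, and a first test for any description of tightness is its behaviour under the same operation.

\begin{question}\label{q:main}
Is the connected sum of two closed tight contact manifolds tight?
\end{question}

In dimension three the answer is yes, by a theorem of Colin \cite{Co}, and Wand \cite{Wa} proved that Legendrian surgery preserves tightness as well. As far as we know, Question~\ref{q:main} has been open in every higher dimension. The usual proofs of tightness cannot give a counterexample, since fillability and the non-vanishing of contact homology both pass to connected sums. We show that the answer is no.

\begin{theorem}[Tightness is not preserved by connected sum]\label{thm:main}
In every dimension $2q{+}1\geq15$ there are closed connected tight contact manifolds $Y_1$ and $Y_2$ such that $Y_1\# Y_2$ is overtwisted.
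\end{theorem}

\noindent The construction does not reach dimensions $5$ to $13$. Since the boundary sum of open books supports the contact connected sum, we obtain the following.

\begin{corollary}[Sums of tight open books]
For $q\geq7$ there are open books $(W_1,\varphi_1)$ and $(W_2,\varphi_2)$ with $2q$-dimensional Weinstein pages which support tight contact structures, while $(W_1\natural W_2,\varphi_1\natural\varphi_2)$ supports an overtwisted one.
\end{corollary}

The main new ingredient is a way of proving tightness that makes no use of closed Reeb orbits, and so is not tied to characteristic zero. A standard Legendrian unknot in a cosphere bundle $S^*M$ is the microsupport of a simple sheaf on $M$, which we call an \emph{unknot sheaf}. We allow coefficients in any non-zero commutative ring spectrum $R$, twisted by any map $M\to B\Pic(R)$. Two sheaves are \emph{orthogonal} if there are no morphisms between them in either direction; Section~\ref{ss:sheaves} has the precise definitions.

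\begin{theorem}[A criterion for tightness]\label{thm:criterion}
Let $M$ be a closed manifold of dimension at least three and let $\Lambda\subset S^*M$ be a link of standard Legendrian unknots. Suppose that, for some coefficients and some twisting, the components of $\Lambda$ have pairwise orthogonal unknot sheaves. Then contact $(+1)$-surgery on $\Lambda$ is tight.
\end{theorem}

Each of $Y_1$ and $Y_2$ is obtained by surgery on two unknots. We prove that $Y_1$ is tight using rational coefficients, and that $Y_2$ is tight using twisted coefficients of characteristic two. The two choices are incompatible, and we turn this incompatibility into a loose chart. The same construction gives non-loose Legendrian spheres whose connected sum is loose (Theorem~\ref{thm:legendrian}).

Several ideas come from earlier work. Moore spaces were used to invert primes in Floer theory by Abouzaid--Seidel \cite{AS} and Lazarev--Sylvan \cite{LS}, and the link defining $Y_1$ is modelled on the latter paper. Rigidity that is visible only with twisted coefficients appears in the work of Ekholm \cite{Ek}, Murphy--Siegel \cite{MS} and Siegel \cite{Si}. Legendrian handle slides are due to Ding--Geiges \cite{DG} and Casals--Murphy \cite{CM}, and their effect on sheaves is an analogue of the exact triangles of Ganatra--Pardon--Shende \cite{GPS}. For the contact homology of $(+1)$-surgeries, including a tight $3$-manifold for which it vanishes, see \cite{Av2,ALZ}. We also recall that Z.~Zhou has given weakly fillable examples for which the higher-dimensional analogue of Wand's theorem fails; we have not checked the precise statement and do not use it.

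\subsection*{Outline of the proof of Theorem \ref{thm:main}}
We have $Y_i$ as the surgery on a link $A_i\cup B_i$, and the linking of $B_i$ with $A_i$ is measured by a finite complex. For $i=1$ this is the Moore space $\Sigma\RP^2$, which is rationally acyclic. For $i=2$ it is a $2$-sphere with an acyclic local system, and this local system becomes trivial when pulled back by a map of degree two. Theorem~\ref{thm:criterion} applies in both cases.

After surgery, a suitable parallel copy of $A_i$ is a standard unknot. The connected sum $K$ of the two copies is therefore a standard unknot in $Y_1\#Y_2$, and it is linked with both $B_1$ and $B_2$. We slide $B_2$ over $B_1$. This replaces the $2$-sphere by one that covers it with degree two, after which the linking of $B_2$ with $K$ can be confined to a Darboux ball. Sliding $K$ over $B_2$ then pushes one sheet of $K$ through another, so that $K$ is loose. By Casals--Murphy--Presas \cite{CMP}, the manifold $Y_1\#Y_2$ is overtwisted.

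\subsection*{Conventions}
Contact structures are co-oriented, and \emph{tight} means not overtwisted in the sense of \cite{BEM}. Isotopies of Legendrians are Legendrian isotopies. The jet space $J^1Q$ has contact form $dz-p\,dy$ and is identified with the set of covectors in $S^*(Q\times\R)$ that are positive on $\partial_z$. Corners are rounded without comment.

\section{Background}

\subsection{Loose Legendrians and overtwistedness}\label{ss:loose}
Let $D\subset Q$ be a closed disc of codimension zero, given by $|y|\leq1$ in some chart, and put $h(y)=(1-|y|^2)^{3/2}$. An \textbf{eye} over $D$ is a Legendrian sphere in $J^1Q$ whose front consists of the two sheets
\[ g_\pm=k\pm\phi h, \]
where $k$ and $\phi>0$ are smooth near $D$. The \emph{standard eye} has $k=0$ and $\phi=1$. Every eye becomes standard after a fibrewise affine change of $z$. A \textbf{standard unknot} in a contact manifold is a Legendrian isotopic to an eye in a Darboux chart.

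In dimension at least five, a connected sum of two eyes in disjoint Darboux balls, along any framed isotropic arc, is a standard unknot (cf.\ \cite{DR}). Indeed, by Gromov's $h$-principle the arc may be assumed to meet each ball in a standard segment, and one ball can then be retracted along the arc.

A Legendrian link in $S^*M$ contains a \textbf{fish} if, in some coordinates $(u,w,z)\in\R\times\R^{\dim M-2}\times\R$ on $M$, its front is
\[ z=\pm u^{3/2}(1-u), \]
co-oriented upwards, on a neighbourhood of the closed region $\{0\leq u\leq 1,\ w=0,\ |z|\leq u^{3/2}(1-u)\}$. The momenta dual to $w$ are unbounded there, so a fish contains a loose chart in the sense of Murphy \cite{Mu}.

For example, push the lower sheet of an eye up through the upper sheet, transversely, over a non-empty domain. There is then a fish over any arc running from the cusp edge to a first crossing point. If the domain has Euler characteristic zero, this \emph{stabilisation} is formally isotopic to the eye \cite{Mu}, \cite[Chapter 7]{CE}.

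\begin{theorem}\label{thm:quoted}
Let $Y$ be a connected contact manifold of dimension at least five.
\begin{enumerate}
\item (Murphy \cite{Mu}) Formally isotopic closed connected loose Legendrians in $Y$ are isotopic.
\item (Casals--Murphy--Presas \cite[Theorem 1.1]{CMP}) $Y$ is overtwisted if and only if its standard unknot is loose.
\end{enumerate}
\end{theorem}

\subsection{Surgery and slides}
We need to know that every isotopy in a surgered manifold is a sequence of slides, so we give a self-contained account.

\medskip
\noindent\textbf{Spun discs.} Fix a pole in the round sphere $S^q$, and let $\gamma_v$ be the geodesic leaving it with unit velocity $v$. Consider a plane curve $(\theta,r)$ which starts at $(0,0)$ or $(\pi,0)$ and otherwise lies in $\{r>0\}$, together with a function $z$ on it satisfying $dz=-r\,d\theta$. The points
\[ \big(\gamma_v(\theta),\,-r\dot\gamma_v(\theta),\,z\big)\in J^1S^q \]
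form a Legendrian disc. When the curve is a graph $\theta=\vartheta(r)$ for $0\leq r\leq\rho$, with $\vartheta-\vartheta(0)$ odd and $z=z_0$ at $r=0$, we denote the disc by $L(\vartheta,z_0)$. It is embedded, and it misses the zero section exactly when $z_0\neq0$. We say that it has
\[ \text{\emph{type} }+\ \text{ if }\ \vartheta(0)=0,\ z_0>0,\qquad\quad \text{\emph{type} }-\ \text{ if }\ \vartheta(0)=\pi,\ z_0<0. \]
Within a neighbourhood $\cN=\{|p|\leq\rho,\ |z|\leq\rho'\}$, the discs of one type with a given germ at $r=\rho$ form a convex set. They are therefore isotopic in the complement of the zero section. Some curves below are not graphs over $r$. We straighten them by deformations preserving $\int r\,d\theta$, which do not change the heights of the end points.

If a Legendrian meets $\cN$ in a disc of type $+$, an \textbf{exchange} replaces this disc by one of type $-$ with the same germ at the boundary.

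\medskip
\noindent\textbf{Surgery.} Let $0<\delta\ll\delta'$, and let $\vartheta_0$ be a non-increasing function equal to $\pi$ near $0$ and to $0$ on $[\delta,\infty)$. Moving each covector $p$ a distance $\vartheta_0(|p|)$ along the geodesic in the direction $-p$ defines a Dehn twist of $T^*S^q$. It lifts to a strict contactomorphism $\Psi$ of $J^1S^q$ which is the identity for $|p|\geq\delta$. On spun discs, $\Psi$ adds $\vartheta_0$ to $\vartheta$ and changes heights by at most $\pi\delta$.

Let $\Sigma\subset Y$ be a parametrised Legendrian sphere, identify a neighbourhood of it with $J^1S^q$, and put $\Pi=\{|p|\leq\delta,\ |z|\leq\delta'\}$. We glue a second copy $J^*$ of $J^1S^q$ to $Y\setminus\Pi$. The gluing map $J^1S^q\setminus\Pi\to J^*$ is the identity where $z>\delta'$ or $|p|>\delta$, and is $\Psi^{-1}$ where $z<-\delta'$. The result $Y(\Sigma)$ is the contact $(+1)$-surgery on $\Sigma$ \cite{Av,CMP}; we use only this description of it. For a link $\Lambda$ of spheres we write $Y(\Lambda)$.

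Let $\Sigma^*$ be the zero section of $J^*$. The contact flow $(p,z)\mapsto(e^tp,e^tz)$, in either copy, identifies the isotopy classes of closed Legendrians in $Y\setminus\Sigma$, in $Y\setminus\Pi$ and in $Y(\Sigma)\setminus\Sigma^*$. In this way we regard Legendrians in $Y\setminus\Sigma$ as Legendrians in $Y(\Sigma)$.

\begin{definition}[Slides]\label{def:slide}
Let $\cN\subset J^1\Sigma$ be a standard neighbourhood of $\Sigma$ and let $x$ be local coordinates on $\Sigma$. Suppose that $K\cap\cN$ is the $1$-jet of $\varepsilon-2|x|^2$, where $\varepsilon>0$ is very small compared with $\cN$. Put $f=\varepsilon f_0(|x|^2/\varepsilon)$, where $-1\leq f_0'\leq0$, $f_0(v)=1-v$ for $v\leq2$, and $f_0$ is constant for $v\geq3$. Extend $f$ over $\Sigma$ by a negative constant.

The sphere $\Sigma'=j^1f$ meets $K$ only over $x=0$. After a fibrewise affine change of $z$, the two fronts near this point are $z=\pm|x|^2$. Replace them by $z=\pm|\kappa(x)|^2$ over $|x|\geq\eta$. Here $\eta$ is very small and $\kappa$ is a radial map which collapses the disc $|x|\leq\eta$ to the origin, is a diffeomorphism off this disc, satisfies $|\kappa|^2=(|x|-\eta)^{3/2}$ just outside it, and is the identity for $|x|\geq2\eta$.

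This joins $K$ to $\Sigma'$ along a cusp edge. The result is the \textbf{downward slide} of $K$ over $\Sigma$. \textbf{Upward slides} are defined in the same way after applying $(p,z)\mapsto(-p,-z)$.
\end{definition}

Standard neighbourhoods are unique up to isotopy. So, up to isotopy in the complement of $\Sigma$, we may choose $\cN$ and the point $x=0$ as we please, and we may decrease $\varepsilon$.

\begin{lemma}\label{lem:exchange}
Up to isotopy in the complement of $\Sigma$, downward slides are the same as exchanges, and upward slides are the same as their inverses.
\end{lemma}

\begin{proof}
Take $x$ to be normal coordinates at the pole. The $1$-jet of $\varepsilon-2|x|^2$ is $L(r/4,\varepsilon)$, which has type $+$. Perturb $f$ to be strictly decreasing in $\theta$. The slide is then spun from a curve which starts at $(\pi,0)$ at negative height, follows $j^1f$ to the cusp edge, and continues along $\theta=r/4$. So it has type $-$.

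Conversely, consider any disc of type $+$. It is determined by the function $z(r)$. Prescribing the germ at $r=\rho$ prescribes $z$ near $\rho$ and the number $\int z'(r)\,dr/r$. The latter can be adjusted by a $C^0$-small change of $z$ at small values of $r$. Hence the convex set of discs with this germ contains one that equals $L(r/4,\varepsilon)$ near $r=0$, with $\varepsilon$ as small as we like. Its slide is the required disc of type $-$.

Finally, $(p,z)\mapsto(-p,-z)$ takes discs of type $\pm$ to discs of type $\mp$ about the opposite pole. This gives the statement about upward slides.
\end{proof}

\begin{proposition}\label{prop:slides}
Two closed Legendrians in $Y\setminus\Lambda$ are isotopic in $Y(\Lambda)$ if and only if they are connected by a finite sequence of isotopies in $Y\setminus\Lambda$ and slides over components of $\Lambda$. The isotopy realising a slide is supported in the surgered neighbourhood $\cN$.
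\end{proposition}

\begin{proof}
We work with exchanges. Given one, we take $\Pi\subset\cN$ very small. By convexity we may assume that on $[0,\delta]$ we have $\vartheta=0$ for the disc of type $+$ and $\vartheta=\vartheta_0$ for the disc of type $-$. In $J^*$ both become spun discs with $\vartheta(0)=0$, and linear interpolation joins them.

Conversely, a generic isotopy $K_t$ in $Y(\Lambda)$ meets the spheres $\Sigma^*$ at finitely many times. At such a time, say $t=0$, there is one intersection point, the two tangent spaces there are complementary in the contact hyperplane, and the velocity is transverse to this hyperplane. After an ambient isotopy preserving $\Sigma^*$, the Legendrian $K_0$ agrees near $\Sigma^*$ with the cotangent fibre $L(0,0)$. After radial expansion this holds on as large a compact part of $J^*$ as we wish.

Just before and after the crossing, $K_t$ is then isotopic in the complement of $\Sigma^*$ to the Legendrians obtained by replacing the fibre with discs $L(\vartheta_\pm,\pm3\delta')$. These have the boundary germ of the fibre, and $\vartheta_\pm=0$ on $[0,\delta]$. Seen in $Y\setminus\Pi$, they have types $+$ and $-$. So the crossing is an exchange or its inverse.
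\end{proof}

In particular, sliding one component of $\Lambda$ over another does not change $Y(\Lambda)$, nor the isotopy class in it of a Legendrian disjoint from $\cN$.

\begin{lemma}[Parallel copies]\label{lem:parallel}
Let $g$ be a small function on $\Sigma$ such that $0$ is a regular value and $\{g\geq0\}$ is a disc. Then $j^1g$ is a standard unknot in $Y(\Sigma)$, by an isotopy supported near $\Sigma$.
\end{lemma}

\begin{proof}
These functions form a connected set. So we may assume that $g=\varepsilon-2|x|^2$ near a point and that $g$ is far below the function $f$ of Definition~\ref{def:slide} elsewhere. The downward slide is an eye over the complement of a small disc. Enlarging this disc moves the eye into $\{z<0\}$, where it lies in a Darboux chart disjoint from $\Sigma$.
\end{proof}

\begin{lemma}[Sliding across an eye]\label{lem:across}
Let $E$ be an eye over $D$ with sheets $k\pm\phi h$, and let $U$ be a neighbourhood of $E$ in $J^1Q$. There is a smooth function $\beta\geq0$, with $\beta>h$ on $D$ and arbitrarily $C^1$-close to the extension of $h$ by zero, with the following property. Isotopies in $U\setminus E$ and one downward slide over $E$ change $j^1(k+\phi\beta)$ into $j^1(k-\phi\beta)$. An upward slide does the reverse.
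\end{lemma}

\begin{proof}
Take $E$ to be standard, parametrised by $|y|=\sin\theta$ and $z=\cos^3\theta$. Choose a strict standard neighbourhood $\cN\subset U$ which is equivariant under rotations of $y$. The contact Hamiltonian $3z-py$ of the scaling $(y,z)\mapsto(\lambda y,\lambda^3z)$ restricts to $3\cos\theta$ on $E$. So for $\lambda>1$ close to $1$, the enlarged eye $E_\lambda$ is the $1$-jet of a function which decreases from a positive value at $\theta=0$ to a negative value at $\theta=\pi$.

The Legendrian collar $\{z=0,\ p=0,\ |y|\geq1\}$ is spun from a curve which leaves $(\pi/2,0)$ transversely to $\{r=0\}$. It enters $\{r>0\}$, because it meets each $E_\lambda$ along the cusp edge. Let $\beta$ be a radial smoothing of $\lambda^3h(y/\lambda)$. Then $j^1(\pm\beta)$ follows one hemisphere of $E_\lambda$ from its pole to the cusp edge, and then follows the collar. These are discs of types $\pm$ with the same boundary germ, and Lemma~\ref{lem:exchange} applies.
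\end{proof}

\subsection{Slices}
Let $N$ be a manifold and let $(s,p_s)$ be the coordinates of the first factor in $J^1(\R\times N)$. A closed Legendrian link $L\subset J^1(\R\times N)$ is \textbf{centred} if it is transverse to $\{s=0\}$ and $p_s=0$ on the intersection. This intersection is a Legendrian link $\bar L\subset J^1N$, the \textbf{slice} of $L$. Let $\sigma_c$ be the contactomorphism which adds $cs^2$ to $z$ and $2cs$ to $p_s$. We record three facts.

\begin{enumerate}
\item[(C1)] Every isotopy of $\bar L$ is the slice of a centred isotopy of $L$. To see this, extend it to a contact Hamiltonian on $J^1N$ and multiply by a cut-off function of $s$ that equals $1$ near $0$.
\item[(C2)] A centred isotopy with constant slice makes $L$ a product $\bar L\times I$ over a small interval $I\ni0$. Indeed, near $s=0$ the link is the trace of an isotopy of $\bar L$, which we reparametrise.
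\item[(C3)] If $L$ and $S$ are centred and $|c|$ is large, then $L\cap\sigma_cS=\bar L\cap\bar S$. This is uniform in compact families, and follows from the bound $|p_s|\leq C|s|$ on a centred link.
\end{enumerate}

\begin{lemma}[Lifting a slide]\label{lem:lift}
Let $L$ and $S$ be centred with disjoint slices, and let $B\subset L$ be a sphere whose slice is a sphere $\bar B$. Suppose that $\bar L\cup\bar S$ is changed by an isotopy followed by a downward slide of $\bar S$ over $\bar B$. Then, for $c$ large, $L\cup\sigma_{-c}S$ can be changed by a centred isotopy and a slide over $B$ into a centred link with the resulting slice. The same holds for upward slides, with $\sigma_c$ in place of $\sigma_{-c}$.
\end{lemma}

\begin{proof}
Use a strict standard neighbourhood of $\bar B$, with coordinates $\bar x$, and continue the isotopy until $\varepsilon=0$. Lift it to $L$ and $S$ separately by (C1), and apply (C2) so that both end as products near $s=0$. By (C3), for large $c$ the links $L$ and $\sigma_{-c}S$ stay disjoint until the last moment, when they meet in one point.

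Near this point $\sigma_{-c}S$ is the $1$-jet of $-2|\bar x|^2-cs^2$ in $J^1(\bar B\times I)$. Raise it by a very small $\varepsilon$, with a cut-off that is even in $s$, and slide using the coordinates $x=(\bar x,\sqrt{c/2}\,s)$. All the data in Definition~\ref{def:slide} are even in $s$. So the result is centred, and its slice is the slide of $\bar S$.
\end{proof}

\subsection{Twisted sheaves}\label{ss:sheaves}
Let $R$ be a non-zero commutative ring spectrum and $\Pic(R)$ the space of invertible $R$-modules. A \textbf{twisting} on $M$ is a map $M\to B\Pic(R)$. It defines a locally constant sheaf of categories with stalk the category of $R$-modules, and hence a category of twisted sheaves. Where the twisting is trivialised, these are ordinary sheaves of $R$-modules. Changing the trivialisation tensors them with a local system of invertible modules. Thus the microsupport $\SSi(F)\subset S^*M$ is well defined, and the sheaf of morphisms between two twisted sheaves is untwisted.

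We use the microsupport estimates of Kashiwara--Schapira \cite[Chapter V]{KS}. They are local, and they hold for these coefficients; see \cite{RS} and \cite[Section 2]{KL}. We also use the following theorem.

\begin{theorem}[Guillermou--Kashiwara--Schapira \cite{GKS}; see \cite{Ku} for general coefficients]\label{thm:GKS}
Let $M$ be closed. A contact isotopy $\psi_t$ of $S^*M$ induces an equivalence $F\mapsto F_1$ of the category of sheaves, with $\SSi(F_1)=\psi_1(\SSi(F))$. It commutes with tensoring by $R$-modules and does not change sheaves away from the projection of the support of the isotopy. If $\psi_t(\SSi(F))$ is disjoint from $\SSi(G)$ for all $t$, then
\[ \Hom(F_1,G)\simeq\Hom(F,G),\qquad \Hom(G,F_1)\simeq\Hom(G,F). \]
\end{theorem}

This applies to twisted sheaves too. Fragment the isotopy into small isotopies, each supported over a ball on which the twisting is trivial, and apply the theorem there. The last assertion follows as usual from the estimates for the sheaf of morphisms on $M\times[0,1]$ and for its direct image on $[0,1]$.

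Write $V_Z$ for the constant sheaf with stalk $V$ on a locally closed set $Z$, extended by zero. Suppose that over a small box $\SSi(F)$ lies in the upward conormal of a graph $z=g(x)$. Then on this box there are fibre sequences
\begin{equation}\label{eq:local}
T\to F\to V_{\{z<g\}}\qquad\text{and}\qquad V'_{\{z\geq g\}}\to F\to T'
\end{equation}
with $T$ and $T'$ constant. Any point of a Legendrian can be put in this position by an isotopy. Hence a microsupport contained in a connected Legendrian is either empty or equal to it.

Let $E$ be an eye in a coordinate chart $U\times\R\subset M$, where $U$ is an open ball, and put $V_E=V_{\{g_-\leq z<g_+\}}$. The compactly supported sheaves on $U\times\R$ with microsupport in $E$ are exactly the sheaves $V_E$ (cf.\ \cite[Example 5.3.4]{KS}). An \textbf{unknot sheaf} is the image of some $R_E$ under an equivalence as in Theorem~\ref{thm:GKS}.

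\begin{definition}
Sheaves $F$ and $G$ are \textbf{orthogonal} if $\Hom(F,V\otimes G)=0$ and $\Hom(G,V\otimes F)=0$ for every $R$-module $V$.
\end{definition}

The sheaves orthogonal to a given one are closed under cones and under tensoring by modules. A half-open interval has no compactly supported cohomology. Hence $V_E$ is orthogonal to every sheaf that is constant near its support.

\begin{lemma}[cf.\ \cite{STZ}]\label{lem:fish}
A connected Legendrian $K$ that contains a fish is not the microsupport of a twisted sheaf.
\end{lemma}

\begin{proof}
Near the fish, such a sheaf is pulled back from the $(u,z)$-plane. After coning off a constant sheaf, it vanishes on the connected region that surrounds the cusp and lies above and below the front. Let $V$ be its stalk inside the loop, and $V'$ its stalk in the wedge beyond the crossing. Its microstalk at the crossing in the direction $dz$ is $V\oplus V'$, up to a shift. This covector is not in $K$, so $V=0$. Thus the microsupport omits part of $K$.
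\end{proof}

\section{Proofs}

\subsection{The criterion for tightness}
Let $\Lambda=\Sigma_1\cup\dots\cup\Sigma_l\subset S^*M$ have pairwise orthogonal unknot sheaves $D_1,\dots,D_l$. Call a closed connected Legendrian $K\subset S^*M\setminus\Lambda$ \textbf{visible} if $K=\SSi(F)$ for some sheaf $F$ orthogonal to every $D_j$.

\begin{proposition}\label{prop:visible}
Visibility depends only on the isotopy class of $K$ in $(S^*M)(\Lambda)$.
\end{proposition}

\begin{proof}
Isotopies in the complement of $\Lambda$ preserve visibility by Theorem~\ref{thm:GKS}. By Proposition~\ref{prop:slides} it remains to treat slides. Let $K=\SSi(F)$ be visible and consider a downward slide over $\Sigma_1$.

\emph{Step 1: normal form.} Applying Theorem~\ref{thm:GKS} to all the sheaves, we may assume that $\Sigma_1$ is a standard eye $E$ and that $D_1=R_E$. We may also assume that the slide takes place at the top of $E$, in a strict neighbourhood $\cN$ whose coordinates near the top are the jet coordinates of $M$, with $z$ measured from the upper sheet. The sphere $\Sigma'$ of Definition~\ref{def:slide} is then an eye: it is $E$ translated slightly downwards, with a bump on its upper sheet. Put $G=R_{\Sigma'}$.

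The sheaf $G$ is orthogonal to every $D_j$. For $j\neq1$, move $\Sigma'$ to $\Sigma_1$ inside $\cN$. For $j=1$, note that $\{f\geq0\}$ is a disc. So $\Sigma'$ is isotopic in the complement of $E$ to the enlarged eye $E_\lambda$ from the proof of Lemma~\ref{lem:across}, and any sheaf $V_{E_\lambda}$ is constant near the support of $D_1$.

Let $o\in M$ be the point at which the fronts of $K$ and $\Sigma'$ touch. By general position, no other part of the front of $K\cup\Lambda$ passes through $o$. Choose a box $W$ about $o$ in which the front of $K$ is $z=-|x|^2$, the sheaf $G$ is $R_{\{z<|x|^2\}}$, and every $D_j$ is constant.

\emph{Step 2: a morphism from $F$.} Lower the upper sheet of $\Sigma'$ by a small bump function $b(x)$, supported in $W$, non-increasing in $|x|$ and positive at $0$. This gives an eye $\Sigma''$, with sheaf $G'=R_{\Sigma''}$, and a fibre sequence
\[ G'\to G\to R_Z,\qquad Z=\{|x|^2-b(x)\leq z<|x|^2\}. \]
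In $\cN$ we have $\Sigma''=j^1(f-b/2)$. For $0\leq t\leq1$, the function $\varepsilon-2|x|^2-t(f-b/2)$ has its only critical point at $x=0$, where it is positive. So $\Sigma''$ is isotopic to $\Sigma_1$ in the complement of $K$, and $G'$ is orthogonal to $F$.

By \eqref{eq:local} we have on $W$ the composite
\[ F\to V_{\{z<-|x|^2\}}\to V_{\{z<|x|^2\}}\to V_Z. \]
Since $V_Z$ has compact support in $W$, this is a morphism of sheaves on all of $M$. Since $\Hom(F,V\otimes G')=0$, it lifts to a morphism $\alpha\colon F\to V\otimes G$. The cone $H$ of $\alpha$ is orthogonal to every $D_j$, and $\SSi(H)\subset K\cup\Sigma'$.

\emph{Step 3: opening the cusp.} The sheaf $G'$ vanishes near $o$. So on a smaller box $W'$, the morphism $\alpha$ is the composite of the first two arrows above. This gives a fibre sequence
\[ T[1]\to H\to V_{\{-|x|^2\leq z<|x|^2\}} \]
on $W'$, with $T$ constant. Let $\varpi\colon M\to M$ be the identity outside $W'$ and of the form $(x,z)\mapsto(\kappa_z(x),z)$ inside. Here each $\kappa_z$ is a monotone radial map, equal to the map $\kappa$ of Definition~\ref{def:slide} for all heights $z$ reached by the fronts in $W'$.

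On $W'$, the sheaf $\varpi^*H$ is an extension of $V_{\{-|\kappa|^2\leq z<|\kappa|^2\}}$ by a constant sheaf. So its microsupport is contained in the slide of $K$. It is non-empty, since it agrees with that of $F$ away from $\Sigma'$ and $W'$. It is therefore the whole slide.

Finally, $\varpi$ is proper and its fibres are points or discs, so $\varpi^*$ is fully faithful. Also $\varpi^*D_j\simeq D_j$. Hence $\varpi^*H$ is orthogonal to every $D_j$, and the slide is visible.

For an upward slide we work at the bottom of $E$. There the front of $K$ is $z=|x|^2$ and $G=R_{\{z\geq-|x|^2\}}$. Raising the lower sheet of $\Sigma'$ by a bump gives a fibre sequence $R_Z\to G\to G'$, with $G'$ orthogonal to $F$. The second sequence in \eqref{eq:local} gives a morphism
\[ V'_Z\to V'_{\{z\geq-|x|^2\}}\to V'_{\{z\geq|x|^2\}}\to F, \]
which extends over $V'\otimes G$. Step 3 applies to its cone.
\end{proof}

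\begin{proof}[Proof of Theorem \ref{thm:criterion}]
A small eye in a region where all the $D_j$ are constant is visible. It has a formally isotopic stabilisation, which is not visible by Lemma~\ref{lem:fish}. If $(S^*M)(\Lambda)$ were overtwisted, the two would be isotopic by Theorem~\ref{thm:quoted}. This contradicts Proposition~\ref{prop:visible}.
\end{proof}

\subsection{Four eyes}
Put $d=q-1\geq6$. We construct a closed $d$-manifold $N$ and four eyes in $J^1N$, from which the surgery links will be built.

\medskip
\noindent\textbf{The base.} Embed $\RP^2$ in $\R^{d-2}$. Let $\nu_1$ and $\nu_2$ be closed tubular neighbourhoods of $\RP^1$ and $\RP^2$, and let $\nu_3$ be a ball, each lying in the interior of the next. In $\R^{d-2}\times\R$, with last coordinate $t$, put
\begin{align*}
\Omega&=(\nu_3\times[-2,-1])\cup(\nu_2\times[-1,1])\cup(\nu_3\times[1,2]),\\
P&=\Omega\setminus\big((\nu_2\setminus\nu_1)\times(-1,0)\big).
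\end{align*}
Up to homotopy, $P\subset\Omega$ is the inclusion of the bottom cell
\[ S^2=\Sigma\RP^1\subset\Sigma\RP^2=S^2\cup_2e^3. \]
For $|a|<1$, the sets $\Omega\cap\{t\geq a\}$ and $\Omega\cap\{t\leq a\}$ are balls.

Let $\Omega^+\subset S^{d-1}$ be a regular neighbourhood of $\Omega$ and put $O=\Omega^+\times[-1,1]$. Attach a $d$-disc to each end of $O$ along $\Omega^+$, and call the result $N_0$. Then $N_0$ is the union of two discs $D_A$ and $D_B$ with $D_A\cap D_B=O$. Let $N$ be the double of $N_0$; it retracts onto $N_0$. From now on $\Omega$ and $P$ denote their products with $[-\frac12,\frac12]$, which lie in the interior of $O$.

\medskip
\noindent\textbf{The coefficients.} Let $R_1=\Q$, with the trivial twisting. Let $R_2$ be the Tate spectrum $\F_2^{tC_2}$. This is a commutative ring spectrum \cite[Section I.3]{NS}, and $\pi_*R_2=\F_2[u^{\pm1}]$ with $u$ of degree one. The class
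\[ u\in\pi_1R_2=\pi_2\Pic(R_2) \]
has order two, so it extends to a local system $\cL\colon O\to\Pic(R_2)$. Glue the trivial twistings on $D_A$ and $D_B$ by $\cL$, and pull the result back to $N$.

The chains and cochains of $P\simeq S^2$ with coefficients in $\cL^{\pm1}$ are, up to a shift, the cone of multiplication by $u$. Since $u$ is a unit,
\begin{equation}\label{eq:acyclic}
C_*(P;\cL^{\pm1}\otimes V)=0=C^*(P;\cL^{\pm1}\otimes V)\qquad\text{for every $R_2$-module $V$.}
\end{equation}

\medskip
\noindent\textbf{The eyes $\bar A_2$ and $\bar B_2$.} Let $\bar B_2$ be an eye over $D_B$ whose lower sheet is negative, and whose upper sheet $g$ has $0$ as a regular value and satisfies $\{g\geq0\}=P$. Let $\bar A_2$ be an eye over $D_A$ whose lower sheet is non-negative and vanishes on an open neighbourhood $Q\subset O$ of $\Omega$, and whose upper sheet lies above $g$ on $Q$. The two fronts meet only over $\partial P$, and transversely there.

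\medskip
\noindent\textbf{The eyes $\bar A_1$ and $\bar B_1$.} Let $\Delta\subset\operatorname{Int}P$ be a ball obtained by slightly shrinking $P\cap\{t\geq\frac14\}$. Remove a collar from $P$ to obtain a domain $P_1$ of the same shape with $P_1\cap\{t\geq\frac12\}\subset\operatorname{Int}\Delta$. Put $P_2=P_1\cap\{t\leq\frac12\}$. Then $P_1$ is obtained from $P_2$ by attaching a ball along a thickened $\RP^2$, so
\begin{equation}\label{eq:moore}
H_*(P_1,P_2;\Q)=\widetilde H_*(\Sigma\RP^2;\Q)=0.
\end{equation}

Lower $g$, through functions having $0$ as a regular value, to a function $g_1$ with $\{g_1\geq0\}=P_1$ and $g_1<g$ on $\Delta$. Choose $g_2\leq g_1$, equal to $g_1$ outside a compact subset of $\operatorname{Int}\Delta$, with $0$ as a regular value and $\{g_2\geq0\}=P_2$. We keep all these functions above the lower sheet of $\bar B_2$. For small $\eta>0$, let $E_1$ be the eye over $\Delta$ with sheets $g_1+\eta h$ and $g_2-\eta h$. It is disjoint from $\bar A_2$, and its front lies strictly between the sheets of $\bar B_2$.

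Call an eye \emph{local} at a Legendrian $\bar K$ if it lies in a chart $J^1\R^d$ which meets $\bar K$ in the zero section and misses the other components under consideration. The scaling $(y,p,z)\mapsto(\lambda y,\lambda p,\lambda^2z)$ shrinks a local eye towards a point of $\bar K$. If $\bar K$ is connected, the eye can then be carried along $\bar K$ into any other such chart inducing the same orientation of $\bar K$.

Over $\Delta$, the upper sheet of $\bar B_2$ is positive and the lower one is negative. The region between them shows that $E_1$ is local at $\bar A_2$. Let $U_1\subset N\setminus N_0$ be a small ball and $\bar A_1$ an eye over a disc in $U_1$. Join the cusp edges of $\bar A_1$ and $\bar A_2$ by a thin tube, lying over a path that avoids $D_B$, to form
\[ \bar K=\bar A_1\#\bar A_2. \]
Let $\bar B_1$ be the result of carrying $E_1$ along $\bar K$ into a small front chart about a point of the lower sheet of $\bar A_1$.

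\begin{lemma}\label{lem:orthogonal}
For $i=1,2$, the sheaves of the eyes $\bar A_i$ and $\bar B_i$ are orthogonal with coefficients in $R_i$.
\end{lemma}

\begin{proof}
The computation takes place near the intersection of the supports. For $i=1$ we may therefore use the pair $(\bar A_2,E_1)$, untwisted. In both cases we work over $Q$, where the first sheaf may be replaced by $R_{\{z\geq0\}}$. The second is the cone of $R_{\{z<g_-\}}\to R_{\{z<g_+\}}$, where $g_\pm$ are its sheets, extended by $g_1$ outside $\Delta$ if $i=1$.

Let $\cL'$ be a local system on $Q$, and let $e$ be a function with $0$ as a regular value and $\{e\geq0\}$ compact. Then
\[ \Hom\big(R_{\{z<e\}},\cL'_{\{z\geq0\}}\big)=C^*(\{e>0\};\cL'),\qquad
\Hom\big(R_{\{z\geq0\}},\cL'_{\{z<e\}}\big)=C^*(Q,\{e<0\};\cL')[-1]. \]
By Poincar\'e duality, the second complex is a shift of $C_*(\{e\geq0\};\cL')$. So the morphisms in the two directions are the cochains and chains of the pair $(\{g_+\geq0\},\{g_-\geq0\})$. For $i=1$ this pair is $(P_1,P_2)$ up to homotopy, and \eqref{eq:moore} applies. For $i=2$ it is $(P,\emptyset)$. The trivialisations over $D_A$ and $D_B$ differ by $\cL$, so \eqref{eq:acyclic} applies.
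\end{proof}

\begin{lemma}\label{lem:twoslides}
A fish can be created on the component $\bar K$ of the link $\bar K\cup\bar B_1\cup\bar B_2$ by the following moves, in this order:
\begin{enumerate}
\item an isotopy fixing $\bar K$, and a downward slide of $\bar B_2$ over $\bar B_1$;
\item an isotopy, and an upward slide of $\bar K$ over the new $\bar B_2$;
\item an isotopy.
\end{enumerate}
\end{lemma}

\begin{proof}
Carry $\bar B_1$ back to $E_1$. Lower the upper sheet of $\bar B_2$ from $g$ to just above $E_1$, following the chosen path from $g$ to $g_1$ up to a $C^1$-small correction. Zero remains a regular value, so this avoids $\bar K$. By Lemma~\ref{lem:across}, a downward slide moves the sheet to just below $E_1$. Now $\bar B_2$ is an eye whose upper sheet is close to $g_2$.

The domain $P_2$ is a product for $\frac18\leq t\leq\frac12$. So we can lower the upper sheet further, by an isotopy, until it is non-negative exactly on $P_3=P_1\cap\{t\leq\frac18\}$. This set is non-empty and lies in the ball $\Omega\cap\{t\leq\frac18\}$. Let $D'\subset Q$ be a slightly larger ball, disjoint from $\Delta$. Shrink the base of $\bar B_2$ from $D_B$ to $D'$, keeping the front within the region it encloses and unchanged near $P_3$. This avoids $\bar K$ and $E_1$, and at the end $\bar B_2$ is local at $\bar K$.

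Carry $\bar B_2$ into a small front chart about a point of the \emph{upper} sheet of $\bar A_1$. Its cusp edge and lower sheet then lie between the two sheets of $\bar K$, and its upper sheet rises through the upper sheet of $\bar K$ over a copy of $P_3$. Raise the lower sheet of $\bar K$ until it lies just below $\bar B_2$. By Lemma~\ref{lem:across}, an upward slide moves it to just above $\bar B_2$.

The two sheets of $\bar K$ now cross transversely. Take an arc from the cusp edge of $\bar A_1$ to a first crossing point. The closed region between the sheets over this arc misses the front of $\bar B_2$, which lies strictly below the sheet we have moved. It misses the front of $E_1$, which lies over $\Delta$. So there is a fish over this arc.
\end{proof}

\subsection{The manifolds $Y_1$ and $Y_2$}
For $a^2+|y|^2+b^2=1$, the formulas
\begin{equation}\label{eq:model}
s=(4+3b)a,\qquad p_s=a,\qquad p_y=-3by,\qquad z=b^3+(2+3b)a^2
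\end{equation}
define a Legendrian sphere in $J^1(\R\times\R^d)$. It is the image of the standard eye under the contact lift of the linear map $(s,p_s)\mapsto(4s-p_s,s)$, so it is a standard unknot. It has the following properties.

\begin{enumerate}
\item[(K1)] It is centred, its slice is the standard eye, and it lies in $\{|s|\leq7\}$.
\item[(K2)] Off the slice, $sp_s>0$.
\item[(K3)] It is disjoint from each of its non-trivial translates in $s$, and the small translates are parallel copies as in Lemma~\ref{lem:parallel}.
\end{enumerate}

\noindent For (K3), two points with the same $p_s$ and $y$ have the same $a$ and $|b|$. If they also have the same $z$, they have the same $b$. Moreover, the contact Hamiltonian of translation is $-p_s=-a$, whose zero set is an equator.

Apply to \eqref{eq:model} the change of the coordinates $(y,z)$ that takes the standard eye to $\bar A_i$. It multiplies $p_s$ by a positive function and commutes with translation in $s$. We obtain a sphere $K_i\subset J^1(\R\times N)$ with slice $\bar A_i$, which otherwise has the same properties.

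Let $A_i$ be the translate of $K_i$ by $-20$ in $s$. Let $B_i$ be an eye which equals the product of $\bar B_i$ with the interval $|s|\leq30$ and is capped off beyond it. By (K2), every translate of $K_i$ by an amount in $[-20,0]$ is disjoint from $B_i$. Put
\[ \Lambda_i=A_i\cup B_i. \]
This link is centred, with slice $\bar B_i$.

Let $M=T^2\times N$. An open embedding of the $(s,z)$-plane in $T^2$ gives $J^1(\R\times N)\subset S^*M$, and this cosphere bundle has dimension $2d+3=2q+1$. The link $\Lambda_1$ lies in the Darboux chart $J^1(\R\times U_1)$, which is disjoint from $\Lambda_2$. So we may also regard $\Lambda_1$ as a link in the standard sphere. Define
\[ Y_1=S^{2q+1}(\Lambda_1),\qquad Y_2=(S^*M)(\Lambda_2). \]
Then $Y_1\#Y_2=(S^*M)(\Lambda_1\cup\Lambda_2)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{The manifolds $Y_i$ are tight.} Use the coefficients $R=R_i$, with the twisting pulled back from $N$. Let $\mathrm{pr}$ be the projection that forgets $s$. The sphere $A_i$ has an unknot sheaf $D$, compactly supported in $\{|s|<30\}$ and over a ball containing the base of $\bar A_i$. By (K2) and the estimate for proper direct images, $\SSi(\mathrm{pr}_*D)\subset\bar A_i$. Hence $\mathrm{pr}_*D=V_{\bar A_i}$ for some module $V$.

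Near the support of $D$ we have $R_{B_i}=\mathrm{pr}^*R_{\bar B_i}$. So for every module $V'$, adjunction gives
\begin{align*}
\Hom(R_{B_i},V'\otimes D)&\simeq\Hom(R_{\bar B_i},V'\otimes V_{\bar A_i}),\\
\Hom(D,V'_{B_i})&\simeq\Hom(V_{\bar A_i},V'_{\bar B_i})[-1].
\end{align*}
Both vanish by Lemma~\ref{lem:orthogonal}. By Theorem~\ref{thm:criterion}, the manifolds $Y_2$ and $(S^*M)(\Lambda_1)=S^*M\#Y_1$ are tight. Hence so is $Y_1$.

\emph{A standard unknot in the sum.} Using (C2), join $K_1$ to $K_2$ by a thin tube that is symmetric in $s$. This gives a centred sphere $K=K_1\#K_2$ with slice $\bar K$. For a centred link of spheres $\Lambda$ whose slice misses $\bar K$, consider the statement
\begin{equation}\tag{$*$}
(S^*M)(\Lambda)\cong Y_1\#Y_2,\text{ and $\sigma_cK$ is a standard unknot in it for all large $c$.}
\end{equation}

We claim that $(*)$ holds for $\Lambda=\Lambda_1\cup\sigma_{-c_0}\Lambda_2$, for every $c_0\geq0$. The first part is clear, because $\Lambda_1$ and $\Lambda_2$ lie over disjoint parts of $N$. For the second, (K2) shows that the spheres $\sigma_cK_i$ with $c\geq0$ are all disjoint from $\Lambda_i$. By (K3), translation moves $K_i$ in the complement of $\Lambda_i$ to a parallel copy of $A_i$. So by Lemma~\ref{lem:parallel}, each $\sigma_cK_i$ becomes a standard unknot after surgery on $\Lambda_i$. Likewise $\sigma_cK_2=\sigma_{-c_0}\sigma_{c+c_0}K_2$ becomes one after surgery on $\sigma_{-c_0}\Lambda_2$.

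The isotopies for $i=1$ and $i=2$ have disjoint supports. The tube lies over a part of $\R\times N$ over which $\Lambda$ has no points. Thus $\sigma_cK$ is isotopic in the surgered manifold to a connected sum of two eyes in disjoint Darboux balls. By Section~\ref{ss:loose}, this proves the claim.

\emph{The first slide.} Take $c_0$ large, and apply Lemma~\ref{lem:lift} with $L=\Lambda_1$ and $S=\Lambda_2$ to move (1) of Lemma~\ref{lem:twoslides}. We obtain a centred link $\Lambda'$ from $\Lambda$ by a centred isotopy and a slide of one component over another. The slices avoid $\bar K$ throughout, so the isotopy preserves $(*)$ by (C3).

The slide takes place in a compact neighbourhood of $B_1$, which we choose disjoint from $\bar K\times T^*_0\R$. Any compact set disjoint from $\bar K\times T^*_0\R$ is disjoint from $\sigma_cK$ for large $c$. Indeed, a point of $\sigma_cK$ with bounded $p_s$ has $s=O(1/c)$ and $cs^2=O(1/c)$. So by Proposition~\ref{prop:slides}, the statement $(*)$ holds for $\Lambda'$.

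\emph{The second slide.} Apply Lemma~\ref{lem:lift} with $L=\Lambda'$ and $S=K$ to move (2), and apply (C1) to move (3). For large $c$, this changes $\Lambda'\cup\sigma_cK$ into a centred link $\Lambda''\cup K'$, by isotopies and one slide of $\sigma_cK$. By Proposition~\ref{prop:slides}, $K'$ is a standard unknot in $(S^*M)(\Lambda'')\cong Y_1\#Y_2$.

The slice of $\Lambda''\cup K'$ has a fish on the component $\bar K'$. By (C2) we may assume that the whole link is a product near $s=0$. It then has a fish on $K'$, with $s$ as one of the coordinates $w$. So $K'$ has a loose chart in the complement of $\Lambda''$. The standard unknot of $Y_1\#Y_2$ is therefore loose, and $Y_1\#Y_2$ is overtwisted by Theorem~\ref{thm:quoted}.
\end{proof}

\section{Connected sums of non-loose Legendrians}

The slices give a Legendrian version of Theorem~\ref{thm:main}. Here the ambient manifolds are simpler, since each is obtained by surgery on a single standard unknot.

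\begin{theorem}\label{thm:legendrian}
For $2d{+}1\geq13$, the Legendrian spheres
\[ \bar A_1\subset S^{2d+1}(\bar B_1)\qquad\text{and}\qquad \bar A_2\subset\big(S^*(N\times S^1)\big)(\bar B_2) \]
are not loose, but their connected sum $\bar K$ is loose.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:orthogonal}, $\bar A_i$ is visible for the surgery on $\bar B_i\subset S^*(N\times S^1)$, with coefficients in $R_i$. If $\bar A_1$ were loose in $S^{2d+1}(\bar B_1)$, it would also be loose in the connected sum of this manifold with $S^*(N\times S^1)$. So in either case, looseness would make $\bar A_i$ isotopic in $(S^*(N\times S^1))(\bar B_i)$ to a formally isotopic stabilisation. This contradicts Proposition~\ref{prop:visible} and Lemma~\ref{lem:fish}. The sum $\bar K$ is loose by Lemma~\ref{lem:twoslides} and Proposition~\ref{prop:slides}.
\end{proof}

\begin{remark}
Suppose that an invariant of contact manifolds vanishes on overtwisted structures, and is non-zero on a connected sum whenever it is non-zero on both summands. Theorem~\ref{thm:main} shows that it vanishes on some tight manifold in each odd dimension at least $15$. In particular, no contact class over a fixed field that satisfies a K\"unneth formula for connected sums can characterise tightness in these dimensions.
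\end{remark}

\end{document}
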